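\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}

\title{The skew Loebl--Koml\'os--S\'os conjecture\\ holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The skew Loebl--Koml\'os--S\'os conjecture predicts that an $n$-vertex graph with more than $rn$ vertices of degree at least $k$ contains every $k$-edge tree with a colour class of size at most $r(k+1)$. We prove that for every $\eps>0$ and all large $k$, already $(1+\eps)an/k$ vertices of degree at least $k$ force every $k$-edge tree with a colour class of size $a\le(\frac12-\eps)k$. Neither $n$ nor the maximum degree of the tree is restricted. As a corollary, the conjecture holds for large $k$ and every $r\le\frac12$ if its degree bound is raised to $(1+\eps)k$. The proof does not use the regularity lemma.
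\end{abstract}

\section{Introduction}

Loebl, Koml\'os and S\'os conjectured that a graph contains every tree with $k$ edges as soon as half of its vertices have degree at least $k$ (see~\cite{EFLS}). Klimo\v sov\'a, Piguet and Rozho\v n~\cite{KPR} put forward a stronger form, in which unbalanced trees need fewer such vertices.

\begin{conjecture}[Skew Loebl--Koml\'os--S\'os conjecture]\label{skew}
Let $0<r\le\frac12$. Every $n$-vertex graph with more than $rn$ vertices of degree at least $k$ contains every $k$-edge tree that has at most $r(k+1)$ vertices in one colour class.
\end{conjecture}

The proportion $r$ is essentially optimal. Join a clique on $a-1$ vertices completely to a stable set on $k+2-a$ vertices, and take disjoint copies of this graph. A proportion $\frac{a-1}{k+1}$ of the vertices have degree $k$, but no component has a matching of size $a$. For each $a\le\frac{k+1}2$, some $k$-edge tree has both such a matching and a colour class of size $a$.

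Most earlier work concerns $r=\frac12$; see~\cite{survey} for a survey. For dense host graphs, that is, for $k$ linear in $n$, this case was solved approximately in~\cite{AKS,PS} and exactly in~\cite{Zhao,Cooley,HP}. For arbitrary host graphs, Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi~\cite{LKS} proved in a series of four papers that $(\frac12+\eps)n$ vertices of degree at least $(1+\eps)k$ suffice when $k$ is large. For general $r$, an approximate version of Conjecture~\ref{skew} was proved in~\cite{KPR}, for dense host graphs only. Pokrovskiy's hyperstability theorem~\cite{Pok} can carry dense results over to sparse graphs, as in~\cite{DPRS}, but it needs trees of bounded degree.

We prove the asymptotic version for all host graphs and trees of any maximum degree, and we keep the exact degree bound.

\begin{theorem}\label{main}
For each $\eps>0$ there is a $k_0$ such that the following holds for all $k\ge k_0$ and $n\ge1$. Let $T$ be a tree with $k$ edges and a colour class $A$ with $|A|\le(\frac12-\eps)k$. Then every $n$-vertex graph with at least $(1+\eps)|A|n/k$ vertices of degree at least $k$ contains $T$.
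\end{theorem}

We have not been able to remove the factor $1+\eps$, so Conjecture~\ref{skew} is not settled here in its exact form. The error can, however, be moved from the number of vertices to their degree, and then all trees are covered.

\begin{corollary}\label{cor}
For each $\eps>0$ there is a $k_0$ such that for all $k\ge k_0$ and $0<r\le\frac12$, every $n$-vertex graph with at least $rn$ vertices of degree at least $(1+\eps)k$ contains every $k$-edge tree that has at most $r(k+1)$ vertices in one colour class.
\end{corollary}

To deduce this, assume $\eps\le1$, attach $\lfloor\eps k\rfloor$ new leaves to a vertex of the smaller class, and apply Theorem~\ref{main} with $\eps/5$. Corollary~\ref{cor} contains the approximate theorems of both~\cite{LKS} and~\cite{KPR}.

\subsection{Relation to the Erd\H os--S\'os conjecture}

The Erd\H os--S\'os conjecture asks for the same trees under a condition on the average degree. Reed and Stein~\cite{RS} proved it for large dense graphs, and GPT-6 Astra proved it in full by counting vertex orderings (see~\cite{RiS}). That theorem does not imply ours, as our host graphs may have average degree well below $k$. We use neither the theorem nor its proof. Our starting point is the strategy of~\cite{RS} and its predecessors, which embed the cut vertices of the tree into two adjacent clusters and route the rest through a fractional matching. We carry this strategy out in the host graph itself, with no clusters.

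\section{Overview of the proof}

As in~\cite{AKS,LKS,RS}, we cut $T$ into a small trunk and many small pieces. Our pieces are much smaller than usual, with at most $\log k$ vertices each. A leaf whose parent is mapped to a vertex of degree at least $k$ can always be added at the very end, so we postpone such leaves.

\medskip\noindent\textbf{Embedding in sparse graphs.}
The main tool is Lemma~\ref{embed}. It needs many edges whose ends have a good \emph{supply}, which is a well-spread fractional matching reaching out of their neighbourhood. Supplies are related to the skew matchings of~\cite{KPR,DPRS}.

To pack the pieces that hang from the trunk, we put arbitrary prices on the vertices and show that each piece has many cheap copies. By duality the pieces can then be packed fractionally, and a theorem of Kahn~\cite{Kahn} rounds the packing. Cheap copies come from a simple fact (Lemma~\ref{clean}): after $O(k)$ vertices are forbidden, all but $o(k)$ of the remaining vertices of large degree still lie in a subgraph of large minimum degree, however large the graph is. The same fact lets us embed greedily the pieces that join two parts of the trunk. As in~\cite{LKS}, a random partition keeps the different tasks apart.

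\medskip\noindent\textbf{Structure in the host graph.}
Following~\cite{PS,KPR}, we assign the vertices of small degree to those of large degree as far as possible, and study the obstruction. A discharging argument (Claim~\ref{structure}) leaves two cases.

\textbf{Case 1:} Many edges join a vertex that can serve the smaller class of $T$ to one that can serve the larger class. The smaller class then goes to vertices of large degree.

\textbf{Case 2:} The tree is not very unbalanced, and many edges join two vertices of large degree that can serve both classes. Then the class that goes to vertices of large degree may change from piece to piece.

\section{Preliminaries}

We argue along a sequence of instances with $k\to\infty$, to which $O$, $o$ and $\Omega$ refer. We pass to subsequences freely, so a nonnegative quantity that is not $o(f)$ may be assumed to be $\Omega(f)$. Estimates for individual vertices or pieces are uniform. Throughout,
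\[\xi:=k^{-1/1000}.\]

\subsection{Rounding fractional matchings}

\begin{theorem}[Kahn {\cite[Theorem 1.2]{Kahn}}]\label{kahn}
For all $\ell$ and $\gamma>0$ there is an $\alpha>0$ with the following property. Let $f$ be a fractional matching in a hypergraph whose edges have size at most $\ell$. If the edges containing any two given vertices have total weight less than $\alpha$, then there is a matching of size at least $(1-\gamma)\sum_ef(e)$.
\end{theorem}

Fix integers $C=C(k)\le\log k$ tending to infinity so slowly that Theorem~\ref{kahn} holds with $\ell=C+1$, $\gamma=C^{-2}$ and $\alpha=k^{-1/2}$.

\subsection{Partitioning the tree}

\begin{lemma}\label{tree}
Every rooted $k$-edge tree $T$ has a set $Q$ of $o(k)$ vertices, containing the root, such that the following hold.
\begin{enumerate}
\item[(a)] Each component of $T-Q$ has at most $C$ vertices. It is either an \emph{end piece}, with one neighbour in $Q$, called its \emph{hub}, or an \emph{internal piece}, with two neighbours in $Q$.
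\item[(b)] Every hub has distance at least four from every internal piece.
\item[(c)] Given a colour class $A^*$, we can move $o(k)$ vertices from internal pieces to $Q$ so that every vertex of an internal piece with a neighbour in $Q$ lies in $A^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeatedly select a deepest vertex whose subtree has more than $C$ vertices, and delete this subtree. Let $Q_0$ consist of the root, the selected vertices, and the branch vertices of the subtree they span. Then $|Q_0|=O(k/C)$, and each component of $T-Q_0$ has at most $C$ vertices and at most two neighbours in $Q_0$. Fewer than $|Q_0|$ components have two.

Consider such a component $K$, and the path in $K$ that links its two neighbours. If this path has fewer than $3\sqrt C$ vertices, add it to $Q_0$. Otherwise, let the \emph{bush} of a path vertex be that vertex together with everything hanging off the path there. Among the first $\sqrt C$ path vertices, choose four consecutive ones whose bushes have total size $O(|K|/\sqrt C)$. Add the bushes of the first three, and all earlier path vertices. Do the same from the other end. The resulting set $Q$ has size $O(k/\sqrt C)$ and satisfies (a) and (b). For (c), move the bush of the fourth vertex where necessary.
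\end{proof}

We call $Q$ the \emph{trunk}.

\subsection{Cleaning digraphs}

In this subsection, arcs run from a set $U$ of \emph{tails} to a set $W$ of \emph{heads}, and every tail has outdegree at most $k$. The sets $U$ and $W$ may intersect. Deleting a vertex in one of its roles does not affect the other.

\begin{fact}\label{crude}
Suppose that we repeatedly delete heads of indegree less than $\xi k$, and tails that have lost more than $\sqrt\xi k$ outneighbours in this way. Then at most $\sqrt\xi|W|$ tails are deleted by this rule, even if other tails are deleted in between.
\end{fact}

Indeed, fewer than $\xi k|W|$ arcs are lost with the deleted heads. The bound in the next lemma does not depend on the size of the digraph.

\begin{lemma}\label{clean}
Suppose every head has indegree at least $d_0$. Let $U_0\subseteq U$ and $W_0\subseteq W$ be forbidden sets, and let $0<s\le k$ and $d>0$ satisfy $4kd\le sd_0$. Then there are $U'\subseteq U\setminus U_0$ and $W'\subseteq W\setminus W_0$ such that
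\begin{enumerate}
\item[(i)] each head in $W'$ has at least $d$ inneighbours in $U'$,
\item[(ii)] each tail in $U'$ has at most $s$ outneighbours in $W\setminus(W_0\cup W')$, and
\item[(iii)] $|U\setminus(U_0\cup U')|\le\frac{4kd}{sd_0}|U_0|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Delete $U_0$ and $W_0$. Then repeatedly delete heads violating (i) and tails violating (ii), say $h$ heads and $t$ tails in all. Counting the arcs that disappear with these heads gives $st\le dh$. Each of these heads has at least $d_0-d\ge d_0/2$ inneighbours that are forbidden or deleted, so $hd_0/2\le k(|U_0|+t)$. Hence $t\le\frac{2kd}{sd_0}(|U_0|+t)$, which gives (iii).
\end{proof}

\subsection{Systems and supplies}

A \emph{system} in a graph $G_0$ is a set $X$ of $N\geq 1$ vertices of degree at least $k$ in $G_0$, together with a set $N^+(x)$ of neighbours for each $x\in X$. We regard the pairs $(x,y)$ with $y\in N^+(x)$ as arcs, and write $G$ for the undirected graph they form. We require, for some constant $M$, that
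\begin{enumerate}
\item[(S1)] each $x\in X$ has $k-o(k)\le|N^+(x)|\le k$, and degree at most $Mk$ in $G$,
\item[(S2)] each head of an arc has indegree at least $\xi k$, and
\item[(S3)] $|V(G)|=O(N)$.
\end{enumerate}
Given a system, all neighbourhoods are taken in $G$. The set $S:=V(G)\setminus X$ is stable. We write $d(v):=|N(v)\cap X|$ and $s(v):=|N(v)\cap S|$.

Let $h\in V(G)$. A \emph{single entry} at $h$ is a vertex $v\in N(h)\cap X$. A \emph{double entry} at $h$ is a pair $(y,v)$ with $y\in N(h)$ and $v\in N(y)\cap X$; we call $y$ its \emph{root} and $v$ its \emph{partner}. A \emph{supply} at $h$ gives nonnegative weights to the entries so that
\begin{itemize}
\item the entries containing any one vertex have total weight at most $1$, and
\item each double entry has weight at most $1/(\xi^2k)$.
\end{itemize}
Its \emph{type} is $(w_1,w_2)$, where $w_1$ and $w_2$ are the total weights of the single and of the double entries. Either coordinate can be decreased. Every $h$ has a supply of type $(d(h),0)$. A supply of type $(0,w)$ can be filled up with single entries to one with $w_1\ge d(h)-2w$, and to one with $w_1\ge d(h)-w$ if all its roots lie in $S$.

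\begin{lemma}\label{extend}
Let $X'\subseteq X$. Suppose a supply at $h$ of type $(0,w)$ has its partners in $X'$ and its roots outside $X'$. Let $J\subseteq N(h)\setminus X'$ be a set of vertices it does not use, each with at least $b$ neighbours in $X'$. Then the supply extends, by entries from $J\times X'$, to one of total weight at least $\min\{w+|J|,\,b-\xi^2k\}$.
\end{lemma}

\begin{proof}
Take a maximal extension. If some $y\in J$ carries weight less than $1$, then all but at most $\xi^2k$ of its neighbours in $X'$ carry weight $1$.
\end{proof}

\begin{lemma}\label{cover}
Suppose $h$ has no supply of type $(0,w)$, where $w\le k$. Then there is a function $\varphi:V(G)\to\{0,\frac12,1\}$ with $\sum_v\varphi(v)\le w$ such that $\varphi(y)+\varphi(v)\ge1$ for all but at most $4\xi^2k^2$ double entries $(y,v)$ at $h$. In particular, if $c:=|\varphi^{-1}(1)|$, then all but $o(k)$ of the vertices $y\in N(h)$ with $\varphi(y)=0$ satisfy $d(y)\le c+o(k)$.
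\end{lemma}

\begin{proof}
Linear programming duality gives $f:V(G)\to[0,1]$ with
\[\sum_vf(v)+\frac1{\xi^2k}\sum_{(y,v)}\big(1-f(y)-f(v)\big)_+\le w.\]
Choose $\theta\in(0,\frac12)$ uniformly at random. Let $\varphi$ be $0$ where $f<\theta$, be $1$ where $f>1-\theta$, and be $\frac12$ elsewhere. Then $\mathbb E\varphi=f$, and $\varphi(y)+\varphi(v)<1$ has probability at most $4(1-f(y)-f(v))_+$. So for some $\theta$, the sum of $\varphi$ plus $1/(4\xi^2k)$ times the number of failing entries is at most $w$. Finally, if $\varphi(y)=0$, then $y$ is the root of at least $d(y)-c$ failing entries.
\end{proof}

\subsection{Embedding one end piece}

Let $F$ be an end piece, rooted at the neighbour of its hub. Let $p$ be the size of the colour class of $F$ containing the root, let $q$ be the size of the other class, and set $m:=\min\{p,q\}$. Each class contains at most $m$ vertices that have children.

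A single entry will be used to map the class of the root into $X$. After postponing the leaves of the other class, at most $p+m$ vertices have to be embedded. A double entry will be used to map the other class into $X$, and then at most $q+m$ vertices have to be embedded. For a type $(w_1,w_2)$ we therefore set
\[
R:=\frac{w_1}p+\frac{w_2}q,\qquad
\bar n:=\frac1R\Big(\frac{w_1}p(p+m)+\frac{w_2}q(q+m)\Big).
\]
If $q=0$, we only allow $w_2=0$ and omit the second terms. The \emph{demand} of $F$ for this type is
\[D(F):=\max\{1/R,\ \bar n/k\}.\]
One should think of it as the share of the host graph that $F$ uses up.

A \emph{strategy} for $F$ at $h$ embeds $F$ from the root downwards, with the root going to a neighbour of $h$. It may omit leaves whose parents it maps into $X$. At every step it must offer at least $k^{0.9}$ images for the next vertex, of which an unused one is taken.

\begin{lemma}\label{cheap}
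Let $V_2\subseteq V(G)$, $X_2\subseteq X\cap V_2$ and $Y_2\subseteq V_2$. Suppose each vertex of $X_2$ has at least $K=\Omega(k)$ outneighbours in $Y_2$, and each vertex of $Y_2$ has at least $\xi^2k$ inneighbours in $X_2$. Let $h\notin V_2$ have a supply inside $V_2$ whose single entries and partners lie in $X_2$; here double entries may have weight $O(1/(\xi^2k))$. Suppose that each coordinate of its type is $0$ or $\Theta(k)$, and that $h\in X$ if $w_2>0$.

Then for all prices $c:V_2\to[0,\infty)$ with $\sum_vc(v)=K$, there is a strategy for $F$ at $h$ in $V_2$ all of whose outcomes have total price at most
\[(1+o(1))\max\{K/R,\ \bar n\}+\xi|F|.\]
\end{lemma}

\begin{proof}
Let $\tau$ be the $\lceil K-\xi k\rceil$th largest price, and set $e(v):=(c(v)-\tau)_+$. Then
\begin{equation}\label{excess}
\tau\le1+o(1)\qquad\text{and}\qquad\sum_ve(v)\le K-(K-\xi k)\tau.
\end{equation}
Each vertex of $X_2$ has at least $\xi k$ outneighbours in $Y_2$ of price at most $\tau$.

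Discard the entries that contain one of the at most $\xi k$ vertices of price at least $1/\xi$. The \emph{level} of any other vertex is the least multiple of $\xi$ exceeding its price. There are $O(\xi^{-2})$ levels. For each level $\ell$, apply Lemma~\ref{clean} to the arcs from $X_2$ to $Y_2$, with $s=\xi k/2$ and $d=\xi^{10}k$. Forbid the at most $k/\xi$ tails of price above $\ell$, and the heads of price above $\tau$. We obtain sets $U_\ell$ and $W_\ell$ between which all degrees are at least $\xi^{10}k$, and $U_\ell$ misses at most $8\xi^6k$ of the tails of price at most $\ell$. Discard the entries $v$ and $(y,v)$ for which $v\notin U_\ell$, where $\ell$ is the level of $v$.

Group the single entries by their level, and the double entries by the levels of root and partner. In each group of double entries, discard those whose root has weight less than $\xi^3$ in this group. Then discard all groups of weight less than $\xi^5k$. As there are at most $Mk$ roots, each in $O(\xi^{-2})$ groups, the total discarded weight is $O(\xi k)$.

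Each remaining group gives a strategy. For a group of single entries of level $\ell$, map the root of $F$ to one of them, and continue alternately in $W_\ell$ and $U_\ell$. For a group of double entries with partners of level $\ell$, map the root of $F$ to one of their roots and its children to partners of that root, of which there are $\Omega(\xi^5k)$. Then continue alternately in $W_\ell$ and $U_\ell$. In both cases omit the leaves that would go to $W_\ell$.

Choose the group whose dearest outcome is cheapest, and let this price be $\Gamma+\xi|F|$. Every remaining entry $v$ or $(y,v)$ satisfies, respectively,
\[\Gamma\le(p+m)\tau+p\,e(v)\qquad\text{or}\qquad\Gamma\le(q+m)\tau+q\big(e(y)+e(v)\big).\]
Divide these inequalities by $p$ and by $q$, multiply by the weight of the entry, and sum. Each vertex carries weight at most $1$, and discarding changed $R$ and $\bar n$ by factors $1+o(1)$. So~\eqref{excess} gives
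\[\Gamma\le(1+o(1))\Big(\tau\bar n+\big(1-\tau+o(1)\big)\frac KR\Big),\]
and the lemma follows.
\end{proof}

\subsection{Embedding the whole tree}

Let $T$ be a $k$-edge tree, partitioned by Lemma~\ref{tree}. Let $A_0,A_1$ be its colour classes in either order, and apply Lemma~\ref{tree}(c) with $A^*=A_0$. Let $m_0$ be the number of vertices of $A_0$ in internal pieces.

\begin{lemma}\label{embed}
Consider a system in $G_0$, and let $t=\Omega(k)$ satisfy $t\le k/2$. Let $E$ be a set of $\Omega(kN)$ ordered pairs $(u_0,u_1)$ of adjacent vertices with $d(u_1)\ge t$. For $i=0,1$, let $\mathcal W_i$ be a bounded list of types, with all coordinates $0$ or $\Theta(k)$. Suppose each $u_i$ has a supply of each type in $\mathcal W_i$, and that $u_i\in X$ if one of these types has $w_2>0$.

For each end piece $F$ with hub in $A_i$, let $D(F)$ be its demand for some type in $\mathcal W_i$. If $|F|=1$ and all the vertices $u_i$ lie in $X$, we may take $D(F)=0$ instead. If
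\[\frac{m_0}t+\sum_FD(F)\le1-\Omega(1),\]
then $T\subseteq G_0$.
\end{lemma}

\begin{proof}
Let the left side be at most $1-3\delta$, with $\delta>0$ constant. Set $\theta:=\delta/10$ and
\[\lambda_0:=\delta,\qquad\lambda_1:=\frac{m_0}t+\delta,\qquad\lambda_2:=1-\lambda_0-\lambda_1\ge\sum_FD(F)+\delta.\]

\medskip\noindent\textbf{Step 1: weighted walks.}
We find $P\subseteq X$, $r\in\{2,4\}$ and weights on walks $u_0u_1\dots u_r$ with $(u_0,u_1)\in E$ such that
\begin{enumerate}
\item[(a)] the total weight is $\Omega(N)$, and each edge carries weight $O(1/k)$ in each position,
\item[(b)] given $u_0,\dots,u_{r-1}$, the vertex $u_r$ is uniformly distributed on a set $\Gamma(u_{r-1})\subseteq P$ that depends only on $u_{r-1}$ and has size at least $(1-\theta)t$, and
\item[(c)] each vertex of $P$ has at most $t$ neighbours in $P$.
\end{enumerate}

Give weight $1/(k\,d(u_1))$ to each walk $u_0u_1u_2$ with $(u_0,u_1)\in E$ and $u_2\in X$. Since $u_1$ has degree at most $d(u_1)+k$, these weights satisfy (a). By (S1), the walks ending at any one vertex have weight $O(1)$. Let $X^*$ be the set of vertices where this weight is at least $\eta_0$. Here the constant $\eta_0>0$ is so small that at most a $\theta/3$ fraction of the total weight ends outside $X^*$.

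As in Lov\'asz's partition argument~\cite{Lov}, choose $P\subseteq X^*$ to maximise $t|P|-e(G[P])$. Then (c) holds, and each vertex of $X^*\setminus P$ has at least $t$ neighbours in $P$.

If $|X^*\setminus P|=o(N)$, then at most a $\theta/2$ fraction of the weight ends outside $P$. So half of the weight passes through vertices $u_1$ with at least $(1-\theta)d(u_1)$ neighbours in $P$. Keep the walks through these vertices that end in $P$, and take $r=2$.

Otherwise there are $\Omega(kN)$ edges between $P$ and $X^*\setminus P$. Extend each walk ending in $P$ along each edge to a vertex $u_3\in X^*\setminus P$, multiplying its weight by $1/k$. Then split this weight equally among the choices of $u_4\in N(u_3)\cap P$. Now (a) and (b) hold with $r=4$.

\medskip\noindent\textbf{Step 2: a random partition.}
Put each vertex independently into $V_0$, $V_1$ or $V_2$, with probabilities $\lambda_0,\lambda_1,\lambda_2$.

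Call a head \emph{deviant} if fewer than $\lambda_2\xi k/2$ of its inneighbours lie in $V_2$. Apply Lemma~\ref{clean} to the arcs from $X\cap V_2$ to the other heads in $V_2$, with $s=\sqrt\xi k$ and $d=\xi^2k$. Forbid the tails that have a deviant outneighbour, or fewer than $\lambda_2|N^+(x)|-\xi k$ outneighbours in $V_2$. We obtain sets $X_2,Y_2$ as in Lemma~\ref{cheap}, with $K=(\lambda_2-o(1))k$. By Chernoff's bound, the set $X^-:=(X\cap V_2)\setminus X_2$ has expected size at most $Ne^{-\sqrt k}$.

Call a vertex in position $i\in\{0,1\}$ \emph{fit} if, for each $(w_1,w_2)\in\mathcal W_i$, it has a supply as in Lemma~\ref{cheap} of type $(\lambda_2-o(1))(w_1,w_2)$. We claim that unfit vertices meet $o(kN)$ edges in expectation.

Fix the given supplies in advance. At a vertex outside $X$, we may spread the weight equally over all neighbours. We may also spread the weight of each root of degree above $k^3$ equally over its neighbours, which adds only $o(1)$ to the weight at any vertex. Now keep the entries inside $V_2$, and divide the weights of double entries by $\lambda_2$. The two total weights have means $\lambda_2w_1$ and $\lambda_2w_2$, and variance $O(k)$. The weight at a given vertex of $V_2$ has mean at most $1+o(1)$ and variance $O(1/(\xi^2k))$. So by Chebyshev's inequality, the entries at vertices of weight above $1+o(1)$ have expected weight $o(k)$. After deleting these entries and rescaling, we have the required type with probability $1-o(1)$.

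It remains to avoid $X^-$. Call a vertex \emph{spoiled} if more than a $k^{-4}$ fraction of its neighbours lie in $X^-$. The spoiled vertices and their neighbours in $X$ meet only $O(k^6|X^-|)$ edges. At every other vertex, the single entries and partners in $X^-$ have weight $o(k)$. This proves the claim.

Keep the walks with $u_0,\dots,u_{r-1}\in V_0$ and $u_r\in V_1$. Their expected weight is $\Omega(N)$. Discard those in which
\begin{itemize}
\item $u_0$ or $u_1$ is unfit, or
\item $|\Gamma(u_{r-1})\cap V_1|<(1-\theta)\lambda_1|\Gamma(u_{r-1})|$, or
\item $u_r$ has fewer than $\lambda_1t-2\sqrt\xi k-(k-|N^+(u_r)|)$ outneighbours in $V_1\setminus P$.
\end{itemize}
By (c) and $t\le k/2$, the last event is unlikely, as is the second. So by (a), the discarded walks have expected weight $o(N)$. Fix a partition for which the remaining weight is $\Omega(N)$.

\medskip\noindent\textbf{Step 3: minimum degrees.}
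Let $H_i$ always denote the set of vertices in position $i$ of the remaining walks. Initially let $Y_1:=V_1\setminus P$. For a small constant $\eta>0$, apply the following rules for as long as possible.
\begin{enumerate}
\item[(1)] If the walks with a given vertex in a given position weigh less than $\eta$, delete them.
\item[(2)] Delete from $Y_1$ any vertex with fewer than $\xi k$ inneighbours in $H_r$. If $x\in H_r$ has lost more than $\sqrt\xi k$ outneighbours in this way, delete the walks ending at $x$.
\item[(3)] If $y\in H_{r-1}$ and more than a $\theta$ fraction of $\Gamma(y)\cap V_1$ lies outside $H_r$, delete the walks with $u_{r-1}=y$.
\end{enumerate}
By (S3), rule (1) removes weight $O(\eta N)$. By Fact~\ref{crude} and (a), rule (2) removes weight $o(N)$. By (b), rule (3) removes at most $1/\theta$ times the weight that was removed earlier on account of the last vertex of the walk, here or in Step 2. So if $\eta$ is small, some walks survive. Then:
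\begin{enumerate}
\item[(H1)] for $0\le i<r$, each vertex of $H_i$ has $\Omega(k)$ neighbours in $H_{i+1}$, and vice versa;
\item[(H2)] each vertex of $H_{r-1}$ has at least $(1-\theta)^3\lambda_1t\ge m_0+\delta t/2$ neighbours in $H_r$;
\item[(H3)] each vertex of $H_r$ has at least $m_0+\delta t/2$ outneighbours in $Y_1$, and each vertex of $Y_1$ has at least $\xi k$ inneighbours in $H_r$.
\end{enumerate}

\medskip\noindent\textbf{Step 4: the trunk and the internal pieces.}
For $u\in Q\cap A_i$, let $j$ be the distance from $u$ to the set of vertices of $A_0$ in internal pieces. We will map $u$ to $H_{\max\{i,\,r-j\}}$. Since $r$ is even, adjacent trunk vertices go to consecutive sets. By Lemma~\ref{tree}, hubs in $A_i$ go to $H_i$, and the neighbours of internal pieces go to $H_{r-1}$.

In the internal pieces, we map $A_0$ to $H_r$ and the non-leaves of $A_1$ to $Y_1$. We postpone the leaves in $A_1$. Each non-leaf in $A_1$ has a child in its piece, so we use at most $m_0$ vertices of each of $H_r$ and $Y_1$.

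We work from the root downwards. Trunk vertices can be embedded by (H1), as $|Q|=o(k)$. When we reach an internal piece, we apply Lemma~\ref{clean} to the arcs from $H_r$ to $Y_1$, with $s=\xi k$ and $d=\xi^3k$, forbidding all used vertices. By (H3), we get a bipartite graph of minimum degree at least $\xi^3k$ on unused vertices, which misses at most $4\xi k$ unused vertices of $H_r$. By (H2), it contains a neighbour of the image of the piece's parent. So the piece can be embedded greedily.

\medskip\noindent\textbf{Step 5: the end pieces.}
All hubs now lie at fit vertices, and $V_2$ is unused. Postpone the leaves with $D(F)=0$. For any prices on $V_2$ of total $K$, Lemma~\ref{cheap} gives strategies for the other end pieces whose total price is at most
\[(1+o(1))k\sum_FD(F)+\xi k\le K.\]
Running a strategy with uniformly random choices gives a distribution on embeddings. By the separating hyperplane theorem, we can choose for each $F$ a mixture of such distributions so that every vertex of $V_2$ is used at most once in expectation.

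Form a hypergraph whose edges consist of a label $F$ and the image of an embedding of $F$. The distributions define a fractional matching that saturates all labels. A random embedding contains a given vertex with probability $O(Ck^{-0.9})$, and two given vertices with probability $O(C^2k^{-1.8})$. So every pair lies in edges of total weight less than $k^{-1/2}$. By Theorem~\ref{kahn}, all but $k/C^2$ of the pieces have disjoint embeddings. The others have $o(k)$ vertices in total, and we embed them greedily in $H_0\cup H_1$ using (H1).

Finally we add the postponed leaves. This is possible as their parents are mapped to vertices of degree at least $k$ in $G_0$.
\end{proof}

\section{The proof of Theorem~\ref{main}}

\subsection{Choosing the constants and a counterexample}

Suppose the theorem fails for some $\eps<\frac12$. Take a sequence of counterexamples $(G_0,T)$ with $k\to\infty$. Let $B$ be the other colour class of $T$, and let $L$ be the set of vertices of degree at least $k$ in $G_0$.

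Suppose first that $|A|\le\eps k/16$. Fewer than $|A|$ vertices of $B$ are non-leaves, and it suffices to embed these and $A$, with $A$ in $L$. If $L$ spans at least $\eps k|L|/8$ edges, then $G_0[L]$ has a subgraph of minimum degree at least $2|A|$. Otherwise at least
\[(1-\eps/4)k|L|>|A||L|+|A|n\]
edges leave $L$, and they contain a subgraph of minimum degree at least $|A|$. In both cases we can embed greedily.

So we may assume that $|A|/k$ converges to a limit in $(0,\frac12)$. Choose $a'$ and $a$, both constant multiples of $k$, such that
\[|A|<a'<a<\min\{(1+\eps/2)|A|,\ k/2\},\]
with all gaps $\Omega(k)$. Set
\[\rho:=\frac ka-1>1.\]
Then $n\le(\rho+1-\Omega(1))|L|$. We root $T$ arbitrarily and partition it by Lemma~\ref{tree}.

\subsection{Preparing $G$}

Choose $k$ neighbours $N^+(x)$ for each $x\in L$. In the graph formed by these arcs, at most $2|L|/M$ vertices have degree above $Mk$, where $M$ is a large constant. Delete them as tails, and clean the remaining arcs as in Fact~\ref{crude}. This deletes $o(|L|)$ further tails and leaves a system. If $M$ is large enough, then
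\begin{equation}\label{count}
|S|\le(\rho-\Omega(1))N.
\end{equation}

Call a vertex $v$ \emph{heavy} if $d(v)\ge a$, and \emph{light} otherwise. Call $x\in X$ \emph{strong} if it has a supply of type $(0,a')$.

Consider a maximum flow from the light vertices of $S$ to $X$. Each light vertex of $S$ may send $1$, each vertex of $X$ may receive $\rho$, and each edge has capacity $1/(\xi k)$. A minimum cut splits the light vertices of $S$ into $S_0$ and $S_1$, and splits $X$ into $X_0$ and $Z$, so that
\begin{enumerate}
\item[(F1)] each vertex of $S_1$ sends $1$, all of it to $Z$,
\item[(F2)] each vertex of $X_0$ receives $\rho$, all of it from $S_0$, and
\item[(F3)] all edges between $S_0$ and $Z$ are saturated, so each vertex of $Z$ has $o(k)$ neighbours in $S_0$.
\end{enumerate}
For $z\in S_0$, let $f(z)$ be the flow from $z$ to $X_0$. By (F2) and~\eqref{count},
\begin{equation}\label{surplus}
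|S_1|+\sum_{z\in S_0}(1-f(z))=|S_0|+|S_1|-\rho|X_0|\le\rho|Z|-\Omega(N).
\end{equation}

Let $x\in Z$. The flow leaving $N(x)\cap S_1$, divided by $\rho$, is a supply at $x$. Extend it by Lemma~\ref{extend}, using the heavy neighbours of $x$ in $S$. By (F1) and (F3), we find that
\begin{equation}\label{Zsupply}
\begin{gathered}
\text{each $x\in Z$ has a supply of type $\big(0,\ \min\{a,s(x)/\rho\}-o(k)\big)$}\\
\text{with all roots in $S$.}
\end{gathered}
\end{equation}
A light $x\in X$ has $s(x)\ge k-a-o(k)=\rho a-o(k)$. So all light vertices of $Z$ are strong. Let $Z^+$ be the set of heavy vertices of $Z$.

\subsection{Finding adjacent vertices for the hubs}

\begin{claim}\label{structure}
At least one of the following holds.
\begin{enumerate}
\item[(1)] There are $\Omega(kN)$ edges joining a strong vertex to a heavy vertex.
\item[(2)] We have $\rho<2$, and $Z^+$ spans $\Omega(kN)$ edges.
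\end{enumerate}
\end{claim}

\begin{proof}
Suppose not. Call an edge \emph{rare} if it is as in (1), or if $\rho<2$ and it lies in $Z^+$. There are $o(kN)$ rare edges. By (S1), all but $o(N)$ vertices of $X$ are \emph{typical} in the following sense: they meet $o(k)$ rare edges, and so do all but $o(k)$ of their neighbours in $X$.

We distribute charge in two rounds. First, each $z\in S_1$ gives $1/d(z)$ to each neighbour, and each $z\in S_0$ gives $(1-f(z))/a$ to each neighbour. As these vertices are light, the total charge is at most $\rho|Z|-\Omega(N)$ by~\eqref{surplus}. Second, each light $y\in X_0$ that is not strong passes $1/d(y)$ to each of its neighbours in $Z^+$.

No vertex ends with charge below $-1$. We show that typical vertices of $X_0$ end with at least $-o(1)$, and typical vertices of $Z$ with at least $\rho-o(1)$. This is a contradiction.

\medskip\noindent\textbf{Vertices of $X_0$.}
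Let $y\in X_0$ be typical, light and not strong. Let $J:=N(y)\cap Z^+$ and $g:=|J|$, and let $h$ be the number of heavy neighbours of $y$ in $S$. The flow from $N(y)\cap S_0$ to $X_0$, divided by $\rho$, is a supply at $y$ of type $(0,w)$, where $\rho w=\sum_{z\in N(y)\cap S_0}f(z)$. We claim that
\begin{equation}\label{key}
w+\frac{g+h}\rho\le a.
\end{equation}

Suppose $\rho\ge2$, and take $\varphi$ from Lemma~\ref{cover}, with total at most $a'$. The entries of our supply have weight at most $1/(\xi k)$, so the failing ones have weight $o(k)$. Hence $\varphi$ has total at least $w-o(k)$ on $S_0\cup X_0$. Moreover, $\varphi\ge\frac12$ on all but $o(k)$ heavy neighbours of $y$. So $w+(g+h)/2\le a'+o(k)$, which gives~\eqref{key}.

Suppose $\rho<2$. Apply Lemma~\ref{extend} twice with $X'=X\setminus J$. First add the $h$ heavy neighbours in $S$, each of which has at least $a-g$ neighbours in $X'$. Then add the vertices of $J$, all but $o(k)$ of which have $a-o(k)$ neighbours in $X'$ because $y$ is typical. The resulting supply has weight at least $\min\{a,\ w+h+g\}-o(k)$. As $y$ is not strong, \eqref{key} follows again.

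In the first round, $y$ receives at least $(s(y)-h-\rho w)/a$. We have $s(y)\ge k-d(y)-o(k)$ and $k-\rho a=a$. So by~\eqref{key}, this amount is at least
\[\frac{a-d(y)+g}a-o(1).\]
If $g>0$, then $y$ passes on $g/d(y)$, which is at most $(a-d(y)+g)/a$ since $g\le d(y)\le a$.

\medskip\noindent\textbf{Vertices of $Z$.}
Let $x\in Z$ be typical. If $x$ is light, then it is strong, so it has $o(k)$ heavy neighbours. By (F3), it has at least $\rho a-o(k)$ neighbours in $S_1$, and each gives it more than $1/a$.

Now let $x$ be heavy. Then $x$ has $o(k)$ strong neighbours, and all light vertices of $Z$ are strong. With (F3), this shows that all but $o(k)$ light neighbours $y$ of $x$ give it $1/d(y)$. If $x$ is strong, then it has $o(k)$ heavy neighbours, so it receives at least $(k-o(k))/a>\rho$.

If $x$ is not strong, take $\varphi$ and $c\le a'$ from Lemma~\ref{cover}. At most $c+2(a'-c)$ vertices have $\varphi>0$. So at least $k-2a'+c-o(k)$ neighbours $y$ of $x$ have $d(y)\le c+o(k)$, and in particular are light. Thus $x$ receives at least
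\[\frac{k-2a'+c-o(k)}{c+o(k)}\ge\frac{k-2a+a}a=\rho,\]
where we use $c\le a'$, $a-a'=\Omega(k)$ and $k>2a$.
\end{proof}

\subsection{The embedding, Case 1: strong vertices with heavy neighbours}

Suppose Claim~\ref{structure}(1) holds. Apply Lemma~\ref{embed} with $A_0=A$ and $t=a$, where $u_0$ is the strong end and $u_1$ the heavy end of an edge. Take $\mathcal W_0=\{(0,a')\}$ and $\mathcal W_1=\{(a,0)\}$.

An end piece with hub in $A$ has $q$ vertices in $A$. Its demand is at most $\max\{q/a',2q/k\}=q/a'$, and is $0$ if $q=0$. An end piece with hub in $B$ has $p$ vertices in $A$, and its demand is at most $\max\{p/a,2p/k\}=p/a$. Hence
\[\frac{m_0}t+\sum_FD(F)\le\frac{|A|}{a'}=1-\Omega(1).\]
So $T\subseteq G_0$, a contradiction.

\subsection{The embedding, Case 2: many edges in $Z^+$}

Suppose Claim~\ref{structure}(2) holds, so that $k<3a$. Write each edge of $G[Z^+]$ as $x_Ax_B$ with $d(x_A)\le d(x_B)$. The vertices $x_A$ will host the hubs in $A$, and the vertices $x_B$ those in $B$.

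In Lemma~\ref{embed}, we let $A_0$ be the class with fewer vertices in internal pieces, and order the edges accordingly. Up to an error of $o(k)$, the internal pieces then contain $m_0$ vertices of $A_0$ and $m_1\ge m_0$ vertices of $A_1$. All hubs go to $X$, so pieces with $q=0$ have demand $0$. We distinguish two subcases.

\subsubsection*{Case 2.1: $d(x_A)\le(1-\gamma)k$ on $\Omega(kN)$ edges, for some constant $\gamma>0$.}

Let $\gamma'>0$ be a much smaller constant. For some $d=a+i\gamma'k\le(1-\gamma)k$ with $i\ge0$ an integer, there are $\Omega(kN)$ edges with $d\le d(x_A)\le d+\gamma'k$. We keep only these. Set
\[\nu:=\frac{k-d}\rho,\qquad u:=\frac\nu a\in(0,1],\qquad\alpha:=\frac1d,\qquad\beta:=\frac{1-u}d.\]
Then $d-\nu=k(1-u)$. Using $d\le k$ and $\rho>1$, one checks that
\begin{equation}\label{ab}
\alpha a+\beta(k-a)=1,\qquad\alpha\ge\frac1k,\qquad\alpha+\beta\ge\frac2k,\qquad\alpha-\beta\ge\frac\gamma{\rho a}.
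\end{equation}
Both $x_A$ and $x_B$ have supplies of type $(d,0)$. By~\eqref{Zsupply}, $x_A$ also has one of type $\kappa(d-\nu,\nu)$, where $\kappa:=1-2\gamma'/\gamma$. The factor $\kappa$ increases demands by a factor of at most $1/\kappa$. Ignoring it for now, we show that each end piece $F$ has a type for which
\begin{equation}\label{lin}
D(F)\le\alpha|F\cap A|+\beta|F\cap B|.
\end{equation}

If the hub is in $B$, then $p=|F\cap A|$. For the type $(d,0)$, the demand is $\max\{p/d,(p+m)/k\}$, which is at most $\alpha p+\beta q$ by~\eqref{ab}.

If the hub is in $A$, then $q=|F\cap A|$. When $p\le q$, the type $(d,0)$ gives demand $\max\{p/d,2p/k\}\le\alpha q+\beta p$. When $p>q\ge1$, we use the type $(d-\nu,\nu)$. By the Cauchy--Schwarz inequality,
\[
R(\alpha q+\beta p)\ge\Big(\sqrt{\nu\alpha}+\sqrt{(d-\nu)\beta}\Big)^2
=\frac{ua+(1-u)^2k+2(1-u)\sqrt{uak}}{ua+(1-u)k}.
\]
This is at least $1$, because $2\sqrt{uak}\ge uk$ follows from $k<3a$. Furthermore, $\bar n=2q+\vartheta(p-q)$, where
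\[\vartheta=\frac{d-\nu}{pR}\le\frac{d-\nu}d=k\beta.\]
So by~\eqref{ab}, $\bar n/k\le(\alpha+\beta)q+\beta(p-q)=\alpha q+\beta p$. This proves~\eqref{lin}.

Take $t:=\min\{d,k/2\}$. By~\eqref{ab}, we have $m_0/t\le\alpha m_0+\beta m_1+o(1)$. Since $\alpha\ge\beta$, this bound does not decrease if we instead charge $\alpha$ to the vertices of $A$ and $\beta$ to those of $B$. Altogether,
\[
\kappa\Big(\frac{m_0}t+\sum_FD(F)\Big)\le\alpha|A|+\beta|B|+o(1)=1-(\alpha-\beta)(a-|A|)+o(1).
\]
By~\eqref{ab}, the right side is at most $1-\Omega(\gamma)$, independently of $\gamma'$. If $\gamma'$ is small enough, Lemma~\ref{embed} embeds $T$, a contradiction.

\subsubsection*{Case 2.2: $d(x_A)\ge k-o(k)$ on $\Omega(kN)$ edges.}

Pass to a subgraph of these edges that still has $\Omega(kN)$ edges and has minimum degree at least $2w$, where $w=\Omega(k)$ is an integer with $w\le k/5$. Let $x$ be a vertex of this subgraph. Choose $2w$ neighbours of $x$ in it as roots and $2w$ partners for each root, and give each entry weight $1/(4w)$. This is a supply of type $(0,w)$. So $x$ has supplies of types $(k-o(k),0)$ and $(w_1,w)$, where $w_1=k-2w-o(k)$.

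We show that each end piece has a type for which
\begin{equation}\label{lin2}
D(F)\le\frac1k\Big(p+q-\frac w{2k}|p-q|\Big).
\end{equation}
If $p\le q$, the first type gives demand $2p/k$. If $p>q\ge1$, use the second type. Then
\[R(p+q)=w_1+w+\frac{wp}q+\frac{w_1q}p\ge w_1+w+2\sqrt{ww_1}\ge k+w.\]
Also $\bar n=2q+\vartheta(p-q)$ with $\vartheta=w_1/(pR)\le w_1/(w_1+w)\le1-w/k$. These two bounds give~\eqref{lin2}.

Take $t:=k/2$. Then $m_0/t=(m_0+m_1-(m_1-m_0))/k$. Summing~\eqref{lin2} and using the triangle inequality, we obtain
\[\frac{m_0}t+\sum_FD(F)\le1-\frac w{2k}\cdot\frac{|B|-|A|}k+o(1)=1-\Omega(1),\]
since $|B|-|A|\ge2\eps k$. So Lemma~\ref{embed} embeds $T$. This final contradiction proves Theorem~\ref{main}.\qed

\end{document}
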